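# Coresets of Functionals and the Weak Banach–Mazur Distance

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how far apart two $n$-dimensional real normed spaces can be in the weak Banach–Mazur distance of Tomczak-Jaegermann. We prove that this distance is at most $n^{7/10}$ times a fixed power of $\log n$. The best previous bound we know of, due to Rudelson (1995), has exponent $13/14$. Our proof extracts small coresets of linear functionals by a dual-set barrier method. We do not determine the optimal exponent.

## 1 Introduction

By John's theorem, any two $n$-dimensional normed spaces are at Banach–Mazur distance at most $n$, and Gluskin [Glu81] showed that this order is attained. Tomczak-Jaegermann [TJ84] introduced a weaker distance, in which the identity of one space only has to be a *sum* of operators that factor through the other. This distance bounds the ratio of the values that any operator ideal norm takes on the two identities. How large it can be is a long-standing problem; see [TJ89, Rud95], and [LS26] for a survey of the area. The pair $\ell_1^n,\ell_2^n$ gives $\sqrt n$. Rudelson [Rud95] proved the upper bound $Cn^{13/14}\log^{15/7}n$.

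We lower the exponent to $7/10$. One step of our proof adapts the coreset construction for regression of Boutsidis, Drineas and Magdon-Ismail [BDM12]. That construction looks at the response and then selects a few weighted data points, controlling a spectral quantity and a scalar quantity at the same time. In our setting the data points lie in the unit ball, and the response is a dual certificate for the weak distance.

### 1.1 Problem Setup

Let $X$ and $Y$ be real normed spaces of dimension $n$. The *weak factorization constant* of $X$ through $Y$ is
$$q(X,Y)=\inf\Big\{\sum_i\|S_i\|\,\|T_i\| \;:\; I_X=\sum_i T_iS_i,\quad S_i:X\to Y,\quad T_i:Y\to X\Big\}.$$
The sums are finite; the usual definition with integrals gives the same number. The *weak distance* is
$$\mathrm{wd}(X,Y)=\max\{q(X,Y),\,q(Y,X)\}.$$

#### 1.1.1 Matrix Formulation

We identify each space with $\mathbb R^n$. We write $K$ for the unit ball of $X$, $K^\circ$ for its polar, $\|\cdot\|_*$ for the dual norm, and $|\cdot|$ for the Euclidean norm. A *contraction* is an $n\times n$ matrix of spectral norm at most one.

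Call a matrix $A$ *admissible* for $(X,Y)$ if
$$\operatorname{tr}(ATS)\le\|S\|\,\|T\|\qquad\text{for all } S:X\to Y,\ T:Y\to X .$$
The number $q(X,Y)$ is the gauge of $I$ with respect to the convex hull of the products $TS$ with $\|S\|,\|T\|\le1$. By duality,
$$q(X,Y)=\max\{\operatorname{tr}A : A\text{ is admissible}\}.\tag{1}$$
Transposing shows that $A$ is admissible for $(X,Y)$ exactly when $A^T$ is admissible for $(X^*,Y^*)$.

We write $f\lesssim g$ if $f\le C(\log 2n)^Cg$ for an absolute constant $C$. When a hypothesis contains this symbol, the constant in the conclusion depends only on the constant in the hypothesis. Appendix A collects the standard facts that we use, numbered (F1)–(F5).

### 1.2 Our contributions

**Theorem 1.** *There is an absolute constant $C$ such that any two $n$-dimensional real normed spaces satisfy*
$$\mathrm{wd}(X,Y)\le C\,n^{7/10}(\log 2n)^C .$$

| Source | Upper bound on $\mathrm{wd}(X,Y)$ |
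|---|---|
| John's theorem | $n$ |
| Rudelson [Rud95] | $Cn^{13/14}\log^{15/7}n$ |
| Theorem 1 | $Cn^{7/10}(\log 2n)^C$ |

*Table 1: Bounds valid for all pairs of $n$-dimensional spaces.*

The proof splits $I_X$ into a bounded number of operators $W$ and bounds each $\operatorname{tr}(AW)$.

#### 1.2.1 Two Tests (Section 2)

We test $A$ against Gaussian operators and against operators that factor through $\ell_1^k$. The first test is the standard random factorization of [BG81]. To our knowledge, the general plan of playing random rotations against $\ell_1$ and $\ell_\infty$ structure goes back to [Rud95].

#### 1.2.2 Coresets of Functionals (Section 3)

The second test needs a short list of functionals that detects $A$ and has small absolute sums on $K$. We obtain it by reversing the dual-set lemma of [BDM12]: we keep a spectral *upper* bound and a scalar *lower* bound. The barrier is that of Batson, Spielman and Srivastava [BSS12].

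Youssef [You14] used barriers to study the ordinary distance to the cube, for which Friedland, Naor and Youssef [FNY26] recently proved the bound $O(n^{2/3})$. Passing through the cube gives nothing for two arbitrary spaces, since the two bounds multiply.

#### 1.2.3 Decompositions of the Identity (Sections 4 and 5)

We construct two decompositions. The first applies Lewis's determinant argument [Lew79] to a set that also contains averages built from random sums. This improves the second test when $K$ is only moderately elongated. The second nests two regularized optimal designs, in the sense of [KW60], so that the long directions of $K$ and of $K^\circ$ can be removed together. Section 6 combines them.

## 2 Two Tests

For $n\times n$ matrices $u,v$ and a standard Gaussian vector $g$, put
$$\ell(u)=(\mathbb E\|ug\|^2)^{1/2},\qquad \ell_*(v)=(\mathbb E\|v^Tg\|_*^2)^{1/2}.$$
We call $W$ **$(a,b)$-round** for $X$ if $W=uv$, where
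$$\ell(u)\lesssim\sqrt n,\qquad \ell_*(v)\lesssim\sqrt n,\qquad \|v\|_{X\to2}\lesssim a,\qquad \|u\|_{2\to X}\lesssim b .$$
By (F1), the first two conditions imply the last two with $a=b=\sqrt n$.

For a matrix $A$ acting on $X$, define
$$\pi_k(A)=\sup\Big\{\sum_{t=1}^k\|A^Th_t\|_* \;:\; \sup_{z\in K}\sum_{t=1}^k|\langle h_t,z\rangle|\le1\Big\}.$$
This is the $1$-summing norm of $A^T$ computed with $k$ vectors. We call $W$ **$(k,Z)$-sparse** for $X$ if
$$\operatorname{tr}(AW)\lesssim \frac{nZ}{k}\,\pi_k(A)\qquad\text{for every matrix }A.$$

**Theorem 2.** *Let $A$ be admissible for $(X,Y)$. Let $W$ act on $X$, and let $\tilde W$ act on $Y$ with $\operatorname{tr}\tilde W\gtrsim n$.*

*(a) If $W$ is $(a,b)$-round and $\tilde W$ is $(\tilde a,\tilde b)$-round, then $\operatorname{tr}(AW)\lesssim(a+\tilde b)(\tilde a+b)$.*

*(b) If $W$ is $(k,Z)$-sparse and $\tilde W$ is $(k,\tilde Z)$-sparse, then $\operatorname{tr}(AW)\lesssim nZ\tilde Z/k$.*

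*Proof.* (a) Write $W=uv$ and $\tilde W=\tilde u\tilde v$. Let $G$ be a standard Gaussian matrix, and put $S=\tilde uGv$ and $T=uG^T\tilde v$. Since $\mathbb E\,G^TBG=(\operatorname{tr}B)I$, we have $\mathbb E\,TS=(\operatorname{tr}\tilde W)W$. Admissibility, Cauchy–Schwarz and (F3) give
$$\operatorname{tr}\tilde W\cdot\operatorname{tr}(AW)\le\mathbb E\|S\|\|T\|\lesssim n\,(a+\tilde b)(\tilde a+b).$$

(b) We first show that
$$\pi_k(A)\,\pi_k(I_Y)\le k.\tag{2}$$
Let $(h_t)$ and $(\tilde h_t)$ be feasible in the two suprema. Choose $x_t$ and $y_t$ in the unit balls with $\langle h_t,Ax_t\rangle=\|A^Th_t\|_*$ and $\langle\tilde h_t,y_t\rangle=\|\tilde h_t\|_*$. Take independent random signs $\sigma_t$ and an independent uniform shift $r$ modulo $k$. The operators
$$S=\sum_t\sigma_t\,y_{t+r}h_t^T,\qquad T=\sum_t\sigma_t\,x_t\tilde h_{t+r}^T$$
have norm at most one, and
$$\mathbb E\operatorname{tr}(ATS)=\frac1k\sum_t\|A^Th_t\|_*\sum_t\|\tilde h_t\|_* .$$
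This proves (2).

Sparsity of $\tilde W$, applied to $I_Y$, gives $\pi_k(I_Y)\gtrsim k/\tilde Z$. So $\pi_k(A)\lesssim\tilde Z$ by (2), and sparsity of $W$ finishes the proof. ∎

## 3 Coresets of Functionals

Let $\xi_m=\sum_{l=1}^m\sigma_le_{\omega_l}$, where the signs $\sigma_l$ and the indices $\omega_l\in\{1,\dots,n\}$ are uniform and independent. Thus $\mathbb E\,\xi_m\xi_m^T=(m/n)I$. Define
$$L_m(v)=\sup\big\{\mathbb E\|v^TC\xi_m\|_*: C\text{ a contraction}\big\}.$$

**Theorem 3.** *Suppose that $\|v\|_{X\to2}\le1$. Let $x_i\in K$, $w_i\in\mathbb R^n$ and $p_i\ge0$ be finite families with*
$$\sum_ip_i\le1,\qquad n\sum_ip_iw_iw_i^T\preceq I .$$
*Then, for every $k$, the operator $W=n\sum_ip_i\,x_iw_i^Tv$ is $\big(k,\ k/\sqrt n+L_k(v)\big)$-sparse.*

The proof has two stages. A deterministic selection, which depends on $A$, reduces the family to $n$ points. Uniform sampling then reduces it to $k$ points. The first stage is the following lemma, whose algorithm and proof are in Appendix B.

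**Lemma 4 (Reversed dual-set sparsification).** *Let $p_i$ and $w_i$ be as in Theorem 3, and let $c_i$ be real numbers with $c=\sum_ip_ic_i>0$. There are indices $i_1,\dots,i_n$ and weights $s_1,\dots,s_n\in(0,1]$ such that*
$$\sum_{t=1}^ns_tw_{i_t}w_{i_t}^T\preceq4I,\qquad s_tc_{i_t}\ge c/2\quad\text{for every }t .$$

**Lemma 5.** *For all $m,k\ge1$ and every matrix $v$,*
$$L_m(v)\lesssim\sqrt{1+m/n}\;\ell_*(v).\tag{3}$$
*If $\|v\|_{X\to2}\le1$ and $C$ is a contraction, then every matrix $A$ satisfies*
$$\mathbb E\|A^Tv^TC\xi_m\|_*\le\pi_k(A)\Big(\sqrt{m/n}+\frac4kL_{km}(v)\Big).\tag{4}$$

*Proof.* Let $N_j$ count the indices $\omega_l$ that equal $j$. Condition on the indices and replace the signs by Gaussians, using (F4). The vector $\xi_m$ becomes $\operatorname{diag}(\sqrt{N_j})\,g$. By (F1),
$$L_m(v)\le\sqrt{\pi/2}\;\ell_*(v)\;\mathbb E\max_j\sqrt{N_j}.$$
Since $\mathbb E\max_jN_j\le\log(n\,\mathbb Ee^{N_1})\le\log n+2m/n$, inequality (3) follows.

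For (4), let $h_1,\dots,h_k$ be independent copies of $h=v^TC\xi_m$. For $z\in K$ we have
$$\mathbb E|\langle h,z\rangle|\le\sqrt{m/n}\,|C^Tvz|\le\sqrt{m/n}.$$
A randomly signed sum of the $h_t$ has the law of $v^TC\xi_{km}$. Hence (F5) gives
$$k\,\mathbb E\|A^Th\|_*\le\pi_k(A)\;\mathbb E\sup_{z\in K}\sum_t|\langle h_t,z\rangle|\le\pi_k(A)\Big(k\sqrt{m/n}+4L_{km}(v)\Big).\qquad∎$$

*Proof (of Theorem 3).* Fix $A$ and put $c_i=w_i^TvAx_i$, so that $c=\operatorname{tr}(AW)/n$. We may assume that $c>0$. Apply Lemma 4, and let $C$ have columns $s_tw_{i_t}/2$. Since $s_t\le1$, the matrix $C$ is a contraction. For every $t$,
$$\|A^Tv^TCe_t\|_*\ge\langle A^Tv^TCe_t,x_{i_t}\rangle=s_tc_{i_t}/2\ge c/4 .$$
Now (4) with $m=1$ yields
$$\operatorname{tr}(AW)\le\frac{4n}k\Big(\frac k{\sqrt n}+4L_k(v)\Big)\pi_k(A).\qquad∎$$

## 4 A Decomposition Using Random Sums

Set $k_0=\lceil n^{3/5}\rceil$.

**Theorem 6.** *For every $X$ we can write $I=W_s+W_r$, where $W_s$ is $(k_0,n^{1/5})$-sparse and $W_r$ is $(n^{1/5},\sqrt n)$-round.*

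For the matrix $v$ constructed below, Theorem 3 and (3) alone would give only $Z=n^{3/10}$. We gain by adding to the determinant problem the objects that could make $L_{k_0}(v)$ large. Optimality then keeps $L_{k_0}(v)$ small. The added objects contribute sparse operators themselves, by (4).

*Proof.* Write $k=k_0$. Let $\mathcal U$ be the convex hull of the following three compact sets of matrices.

1. The matrices $n\,xw^T$, where $x\in K$ and $|w|\le1$.
2. The matrices $n^{4/5}\,\mathbb E[z(\xi_k)\xi_k^T]\,C^T$, where $z$ is any $K$-valued function and $C$ is a contraction.
3. The matrices $U$ with $\ell(U)\le n^{7/10}$.

Each set is closed under right multiplication by contractions. The set $\mathcal U$ is compact and contains a neighborhood of zero. Let $u$ maximize the determinant on $\mathcal U$, and put $v=u^{-1}$. Differentiating along segments gives
$$\operatorname{tr}(vU)\le n\qquad\text{for all }U\in\mathcal U.\tag{5}$$
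Apply (5) to each of the three sets. In the second, choose $z(\xi_k)$ to norm the functional $v^TC\xi_k$. In the third, use (F2). We obtain
$$\|v\|_{X\to2}\le1,\qquad L_k(v)\le n^{1/5},\qquad \ell_*(v)\lesssim n^{3/10}.\tag{6}$$

Write $u=\sum_ip_iU_i$ as a finite convex combination of members of the three sets, with all $p_i>0$. Since $\operatorname{tr}(vu)=n$, every $U_i$ attains equality in (5). Applying (5) to $U_iC$, for all contractions $C$, shows that the trace norm of $vU_i$ is at most $n$. So the trace norm of $vU_i$ equals its trace, and $vU_i$ is symmetric positive semidefinite. Moreover,
$$\sum_ip_i\,vU_i=I,\qquad \sum_ip_i\,U_iv=I.$$
We split the second sum according to the three sets.

*First set.* For $U_i=nx_iw_i^T$, equality in (5) says that $\langle w_i,vx_i\rangle=1$. This forces $w_i=vx_i$, so $vU_i=nw_iw_i^T$. The sum of $np_iw_iw_i^T$ over these indices is therefore at most $I$. By Theorem 3 and (6), this part is $(k,n^{1/5})$-sparse.

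*Second set.* By (3) and (6), $L_{k^2}(v)\lesssim(k/\sqrt n)\,n^{3/10}=kn^{-1/5}$. For $U_i$ in this set, (4) with $m=k$ gives
$$\operatorname{tr}(AU_iv)=n^{4/5}\,\mathbb E\langle A^Tv^TC\xi_k,z(\xi_k)\rangle\lesssim n^{4/5}\big(\sqrt{k/n}+n^{-1/5}\big)\pi_k(A)\lesssim n^{3/5}\pi_k(A).$$
So this part is also $(k,n^{1/5})$-sparse. Let $W_s$ be the sum of the first two parts.

*Third set.* The remainder is $W_r=Uv$ with $\ell(U)\le n^{7/10}$. By (6), the factorization $W_r=(n^{-1/5}U)(n^{1/5}v)$ shows that $W_r$ is $(n^{1/5},\sqrt n)$-round. ∎

Call an operator **spiky** if it is both $(k_0,n^{1/10})$-sparse and $(\sqrt n,n^{1/10})$-round.

**Corollary 7.** *Let $A$ be admissible for $(X,Y)$.*

*(a) If $W$ is spiky for $X$, then $\operatorname{tr}(AW)\lesssim n^{7/10}$.*

*(b) If $Y$ has a spiky operator with trace $\gtrsim n$, then $\operatorname{tr}A\lesssim n^{7/10}$.*

*Proof.* For (a), apply Theorem 6 to $Y$; one of the two parts has trace at least $n/2$. For (b), apply Theorem 6 to $X$ and treat both parts. In every instance we pair a spiky operator with a part from Theorem 6.

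For the sparse part, Theorem 2(b) gives the bound $n\cdot n^{1/10}\cdot n^{1/5}/k_0\le n^{7/10}$. For the round part, Theorem 2(a) gives $(n^{1/5}+n^{1/10})\cdot2\sqrt n\lesssim n^{7/10}$. ∎

## 5 Nested Regularized Decompositions

In this section $X$ is in *$\ell$-position*, meaning that $\ell(I),\ell_*(I)\lesssim\sqrt n$. By (F1), every contraction $J$ then satisfies $\ell(J),\ell_*(J)\lesssim\sqrt n$.

A *covariance on $K$* is a finite convex combination $\Sigma=\sum_ip_ix_ix_i^T$ with $x_i\in K$. If $\Sigma$ is a covariance on $K$ and $\Sigma'$ is a covariance on $K^\circ$, then
$$y^T\Sigma y\le1\ \ (y\in K^\circ),\qquad z^T\Sigma'z\le1\ \ (z\in K),\qquad \operatorname{tr}(\Sigma\Sigma')\le1.\tag{7}$$
The second inequality implies that $\|\Sigma'y\|_*\le|\Sigma'^{1/2}y|$ for all $y$. Consequently, every matrix $J$ satisfies
$$\ell_*(J^T\Sigma')\le\operatorname{tr}(\Sigma'JJ^T)^{1/2}.\tag{8}$$

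**Theorem 8.** *Let $\Sigma'$ be a covariance on $K^\circ$, possibly zero, and put $N=(I+n^{1/5}\Sigma')^{-1}$. There is a covariance $\Sigma$ on $K$ such that the operators*
$$Q_\theta=\Sigma\Big(\Sigma+\frac{\theta^2}{n}N\Big)^{-1}$$
*have the following properties whenever $n^{1/5}\le\theta\le\bar\theta$.*

*(a) $Q_\theta$ is $(k,\ k/\sqrt n+\sqrt n/\theta)$-sparse for every $k\le n$.*

*(b) $Q_\theta$ is $(\sqrt n,\sqrt n/\theta)$-round, and $Q_\theta-Q_{\bar\theta}$ is $(\bar\theta,\sqrt n/\theta)$-round.*

*(c) If $\Sigma'=0$, then $Q_\theta$ is symmetric, $0\preceq Q_\theta\preceq I$, and $z^T(I-Q_\theta)z\le\theta^2$ for all $z\in K$.*

In particular, $Q_{n^{2/5}}$ is spiky. The next theorem removes a spiky operator for $X$ and one for $X^*$ together. It works because the regularizer $N$ is already thin in the directions where $K^\circ$ is long.

**Theorem 9.** *For a suitable choice of $\Sigma'$ in Theorem 8,*
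$$I=Q_{n^{1/5}}+Q'+E_1+E_2,$$
*where $Q'$ is symmetric and spiky for $X^*$, and $E_1,E_2$ are $(n^{1/5},n^{2/5})$-round for $X$.*

### 5.1 Proofs of Theorems 8 and 9

*Proof (of Theorem 8).* Let $\Sigma=\sum_ip_ix_ix_i^T$, with all $p_i>0$, maximize $\det(\Sigma+n^{-3/5}N)$ over covariances on $K$. Put $M_0=\Sigma+n^{-3/5}N$. Differentiating toward $zz^T$ gives
$$z^TM_0^{-1}z\le\operatorname{tr}(M_0^{-1}\Sigma)\le n\qquad(z\in K).$$
Now put
$$\delta=\theta^2/n,\qquad M=\Sigma+\delta N,\qquad H=N^{-1/2}\Sigma N^{-1/2}.$$
Since $M\succeq M_0$,
$$z^TM^{-1}z=\big|(H+\delta I)^{-1/2}N^{-1/2}z\big|^2\le n\qquad(z\in K).\tag{9}$$
If $\Sigma'=0$, then $N=I$ and $I-Q_\theta=\delta M^{-1}$, so (c) follows.

Let $\psi$ be a function on $[0,\infty)$ with $0\le\psi(x)\le\min\{1,\sqrt{x/\delta}\}$. Define
$$u_\psi=N^{1/2}\psi(H),\qquad v_\psi=\psi(H)N^{-1/2}.$$
Then
$$u_\psi u_\psi^T\preceq N\preceq I,\qquad u_\psi u_\psi^T\preceq\Sigma/\delta.\tag{10}$$
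By (7) and (10), $\ell(u_\psi)\lesssim\sqrt n$ and $\|u_\psi\|_{2\to X}\le\delta^{-1/2}=\sqrt n/\theta$.

Next, $v_\psi=u_\psi^TN^{-1}=u_\psi^T+n^{1/5}u_\psi^T\Sigma'$. By (7), (8) and (10),
$$\ell_*(n^{1/5}u_\psi^T\Sigma')\le n^{1/5}\delta^{-1/2}\le\sqrt n,\qquad\text{and hence}\qquad \ell_*(v_\psi)\lesssim\sqrt n.\tag{11}$$
Finally, (9) gives
$$\|v_\psi\|_{X\to2}^2\le n\sup_{x\ge0}\psi(x)^2(x+\delta).\tag{12}$$

Put $\bar\delta=\bar\theta^2/n$. We use three functions, each of which satisfies the required bounds:
$$\psi_1(x)=\sqrt{\frac x{x+\delta}},\qquad \psi_2(x)=\psi_1(x)\,\frac{\bar\delta-\delta}{x+\bar\delta},\qquad \psi_3(x)=\frac{\sqrt{\delta x}}{x+\delta}.$$

For (b), note that $Q_\theta=N^{1/2}H(H+\delta I)^{-1}N^{-1/2}$. Therefore
$$Q_\theta=u_{\psi_1}v_{\psi_1},\qquad Q_\theta-Q_{\bar\theta}=u_{\psi_1}v_{\psi_2}.$$
Since $\psi_2(x)^2(x+\delta)\le\bar\delta$, inequality (12) gives $\|v_{\psi_2}\|_{X\to2}\le\bar\theta$. This proves (b).

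For (a), put $v=v_{\psi_3}/\theta$. Since $\psi_3(x)^2(x+\delta)\le\delta$, inequalities (11) and (12) give
$$\|v\|_{X\to2}\le1,\qquad \ell_*(v)\lesssim\sqrt n/\theta .$$
Let $w_i=n^{-1/2}(H^\dagger)^{1/2}N^{-1/2}x_i$, where $H^\dagger$ is the pseudoinverse. Then $n\sum_ip_iw_iw_i^T$ is the orthogonal projection onto the range of $H$. Each $N^{-1/2}x_i$ lies in that range, so $v^Tw_i=M^{-1}x_i/n$. Hence $Q_\theta=n\sum_ip_ix_iw_i^Tv$. Theorem 3 and (3) now give (a). ∎

*Proof (of Theorem 9).* Apply Theorem 8 to $X^*$, taking the given covariance to be zero. This produces a covariance $\Sigma'$ on $K^\circ$ for which
$$Q'=\Sigma'(\Sigma'+n^{-1/5}I)^{-1}$$
is spiky for $X^*$. With $N=(I+n^{1/5}\Sigma')^{-1}$ we have $Q'=I-N=n^{1/5}N\Sigma'$. Part (c) gives
$$y^TNy\le n^{4/5}\qquad(y\in K^\circ).\tag{13}$$
Since $N$ commutes with $\Sigma'$, we also have
$$Q'N^{-1}Q'=n^{2/5}\Sigma'N\Sigma'\preceq n^{1/5}\Sigma'.\tag{14}$$

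Now apply Theorem 8 to $X$ with this $\Sigma'$. Keep the notation of its proof, with $\theta=n^{1/5}$ and $Q=Q_\theta$. Set
$$E_1=(I-Q)N=\delta NM^{-1}N,\qquad E_2=-QQ'.$$
Then $Q+Q'+E_1+E_2=I$.

We have $0\preceq E_1\preceq N\preceq I$, so $E_1^{1/2}$ is a contraction. By (13), $\|E_1^{1/2}\|_{2\to X}\le n^{2/5}$. For $z\in K$, write $Nz=z-Q'z$ and use $\delta M^{-1}\preceq N^{-1}$. Then (7), (9) and (14) give
$$|E_1^{1/2}z|=\sqrt\delta\,|M^{-1/2}Nz|\le\sqrt{\delta n}+|N^{-1/2}Q'z|\le n^{1/5}+n^{1/10}.$$
So $E_1=E_1^{1/2}E_1^{1/2}$ is $(n^{1/5},n^{2/5})$-round.

For $E_2$, put $u=u_{\psi_1}$. Since $QN=uu^T$, we have $E_2=-uv$ with $v=n^{1/5}u^T\Sigma'$. We already know that $\ell(u)\lesssim\sqrt n$ and $\|u\|_{2\to X}\le n^{3/10}$, and (11) gives $\ell_*(v)\le\sqrt n$. For $z\in K$, inequalities (7), (10) and (14) give
$$|vz|^2\le n^{2/5}z^T\Sigma'N\Sigma'z\le n^{1/5}.$$
Thus $E_2$ is $(n^{1/10},n^{3/10})$-round, which is stronger than we need. ∎

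## 6 Proof of Theorem 1

By (F2), we may put $X$ and $Y$ in $\ell$-position. Their duals are then in $\ell$-position too. By (1) and symmetry, it suffices to show that $\operatorname{tr}A\lesssim n^{7/10}$ for every admissible $A$. Set
$$\theta_1=n^{1/5},\qquad\theta_2=n^{3/10},\qquad\theta_3=n^{2/5}.$$

Apply Theorem 8 to $Y$ with $\Sigma'=0$, and call the resulting operators $P_j$, for $\theta=\theta_j$. Define $P'_j$ in the same way for $Y^*$. Replacing $(X,Y,A)$ by $(X^*,Y^*,A^T)$ exchanges $P_j$ and $P'_j$, and preserves both admissibility and $\operatorname{tr}A$.

**Case 1: $\max\{\operatorname{tr}P_3,\operatorname{tr}P'_3\}\ge n/10$.** Both operators are spiky. Corollary 7(b), applied after the exchange if necessary, gives the result.

From now on both of these traces are below $n/10$. After an exchange, we may assume that $\operatorname{tr}P_2\ge\operatorname{tr}P'_2$. Apply Theorem 9 to $X$ and write $Q_j=Q_{\theta_j}$, so that
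$$I=Q_1+Q'+E_1+E_2.$$
Corollary 7(a), applied to the dual spaces, gives $\operatorname{tr}(AQ')=\operatorname{tr}(A^TQ')\lesssim n^{7/10}$. It remains to treat $Q_1$, $E_1$ and $E_2$.

**Case 2: $\operatorname{tr}P_2\ge n/5$.** Write $Q_1=Q_2+(Q_1-Q_2)$. Let $k=\lceil n^{7/10}\rceil$. By Theorem 8(a), both $Q_2$ and $P_2$ are $(k,n^{1/5})$-sparse. So Theorem 2(b) gives
$$\operatorname{tr}(AQ_2)\lesssim n\cdot n^{2/5}/k\le n^{7/10}.$$

The operator $\tilde W=P_2-P_3$ has trace at least $n/10$ and is $(n^{2/5},n^{1/5})$-round. The operator $Q_1-Q_2$ is $(n^{3/10},n^{3/10})$-round. Theorem 2(a) gives
$$\operatorname{tr}\big(A(Q_1-Q_2)\big)\lesssim n^{3/10}\,n^{2/5},\qquad \operatorname{tr}(AE_i)\lesssim n^{1/5}\,n^{2/5}\quad(i=1,2).$$

**Case 3: $\operatorname{tr}P_2<n/5$.** Put $\tilde W=(I-P'_2)(I-P_2)$. Since $P_2$ and $P_2'$ are positive semidefinite,
$$\operatorname{tr}\tilde W\ge n-\operatorname{tr}P_2-\operatorname{tr}P'_2\ge3n/5 .$$
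By Theorem 8(c), both factors are symmetric contractions, and
$$\|I-P_2\|_{Y\to2}\le n^{3/10},\qquad \|I-P'_2\|_{2\to Y}=\|I-P'_2\|_{Y^*\to2}\le n^{3/10}.$$
So $\tilde W$ is $(n^{3/10},n^{3/10})$-round.

Write $Q_1=Q_3+(Q_1-Q_3)$. The operator $Q_3$ is spiky, so $\operatorname{tr}(AQ_3)\lesssim n^{7/10}$ by Corollary 7(a). The operator $Q_1-Q_3$ is $(n^{2/5},n^{3/10})$-round. Theorem 2(a) gives
$$\operatorname{tr}\big(A(Q_1-Q_3)\big)\lesssim n^{2/5}\,n^{3/10},\qquad \operatorname{tr}(AE_i)\lesssim n^{3/10}\,n^{2/5}\quad(i=1,2).$$

In every case, adding the terms gives $\operatorname{tr}A\lesssim n^{7/10}$. ∎

## 7 Open problems

Theorem 1 does not determine the order of the largest weak distance, and we have no matching lower bound. The exponent $7/10$ comes from pairing a spiky operator with the decomposition of Theorem 6, which uses random sums of a single length. Using several lengths in both spaces might lower it. We have not tried to optimize the power of the logarithm.

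## Appendix A. Background on Gaussian and Rademacher Averages

Below, $C_0$ is an absolute constant. Facts (F1) and (F2) are in [Pis89, Chapters 2 and 3]. The others are in [LT91, Chapters 3, 4 and 6].

**(F1) Ideal property.** The functions $\ell$ and $\ell_*$ are norms. For every contraction $C$, we have $\ell(uC)\le\ell(u)$ and $\ell_*(Cv)\le\ell_*(v)$. Moreover, $\|u\|_{2\to X}\le\ell(u)$ and $\|v\|_{X\to2}\le\ell_*(v)$.

**(F2) $K$-convexity and $\ell$-position** (Figiel–Tomczak-Jaegermann, Lewis, Pisier). For every matrix $v$,
$$\ell_*(v)\le C_0\log(2n)\,\sup\{\operatorname{tr}(vu):\ell(u)\le1\}.$$
Also, every $n$-dimensional space has coordinates in which $\ell(I)=\ell_*(I)\le C_0\sqrt{n\log 2n}$.

**(F3) Chevet's inequality,** combined with the equivalence of Gaussian moments. Let $v:X\to\ell_2^n$ and $u:\ell_2^n\to Y$, and let $G$ be a standard Gaussian matrix. Then
$$\big(\mathbb E\|uGv\|_{X\to Y}^2\big)^{1/2}\le C_0\big(\|v\|_{X\to2}\,\ell(u)+\|u\|_{2\to Y}\,\ell_*(v)\big).$$

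**(F4) Signs and Gaussians.** For vectors $h_l$ in any normed space,
$$\mathbb E\Big\|\sum_l\sigma_lh_l\Big\|\le\sqrt{\pi/2}\;\mathbb E\Big\|\sum_lg_lh_l\Big\|.$$

**(F5) Symmetrization and contraction.** For independent copies $h_1,\dots,h_k$ of an integrable random vector $h$,
$$\mathbb E\sup_{z\in K}\sum_t|\langle h_t,z\rangle|\le k\sup_{z\in K}\mathbb E|\langle h,z\rangle|+4\,\mathbb E\Big\|\sum_t\sigma_th_t\Big\|_* .$$

## Appendix B. Algorithm and Proof of Lemma 4

For a symmetric matrix $B\prec\beta I$, let $\Phi(\beta,B)=\operatorname{tr}(\beta I-B)^{-1}$ be the upper barrier potential of [BSS12]. Put $\beta_t=2+2t/n$.

> **Algorithm 1: Reversed dual-set sparsification.**
>
> **Input:** $p_i,w_i,c_i$ as in Lemma 4.
>
> **Output:** indices $i_t$ and weights $s_t$, for $t=1,\dots,n$.
>
> Start with $B_0=0$. For $t=1,\dots,n$:
>
> 1. Set $F=(\beta_tI-B_{t-1})^{-1}$ and $\Delta=\Phi(\beta_{t-1},B_{t-1})-\Phi(\beta_t,B_{t-1})$.
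> 2. For each $i$, set $m_i=\max\{1,\ w_i^TF^2w_i/\Delta+w_i^TFw_i\}$.
> 3. Choose $i_t$ with $c_{i_t}\ge c\,m_{i_t}/2$.
> 4. Set $s_t=1/m_{i_t}$ and $B_t=B_{t-1}+s_tw_{i_t}w_{i_t}^T$.

*Proof (of Lemma 4).* We show by induction that $B_t\prec\beta_tI$ and $\Phi(\beta_t,B_t)\le n/2$. Both statements hold at $t=0$. Suppose that they hold at $t-1$. Then
$$\operatorname{tr}F\le n/2,\qquad \Delta=\frac2n\operatorname{tr}\big((\beta_{t-1}I-B_{t-1})^{-1}F\big)\ge\frac2n\operatorname{tr}F^2 .$$
Since $\sum_ip_iw_iw_i^T\preceq I/n$,
$$\sum_ip_im_i\le1+\frac1n\Big(\frac{\operatorname{tr}F^2}\Delta+\operatorname{tr}F\Big)\le2 .$$
Therefore $\sum_ip_i(c_i-cm_i/2)\ge0$, and Step 3 can be carried out. Its choice gives $s_t\le1$ and $s_tc_{i_t}\ge c/2$.

Put $w=w_{i_t}$. If $w=0$, the induction step is immediate. Otherwise,
$$1/s_t-w^TFw\ge w^TF^2w/\Delta>0.$$
This implies that $B_t\prec\beta_tI$. The Sherman–Morrison formula then gives
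$$\Phi(\beta_t,B_t)=\Phi(\beta_t,B_{t-1})+\frac{w^TF^2w}{1/s_t-w^TFw}\le\Phi(\beta_t,B_{t-1})+\Delta\le\frac n2 .$$
This completes the induction. At the end, $B_n\prec\beta_nI=4I$. ∎
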